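\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\mbR}{\mathbb{R}}
\newcommand{\mbC}{\mathbb{C}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mbP}{\mathbb{P}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcM}{\mathcal{M}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\rtmap}{\dashrightarrow}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\WDiv}{WDiv}
\newcommand{\NE}{\overline{\operatorname{NE}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
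\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Finiteness of models and termination for Fano fibrations]{Finiteness of models and termination of flips for Fano and Calabi--Yau type fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 14E05, 14B05}
\keywords{Minimal Model Program, Termination of Flips, Finiteness of Models, Fano Fibrations, Izumi's Inequality}

\begin{document}

\begin{abstract}
Let $X\to U$ be a contraction of complex projective varieties whose geometric generic fiber is of Fano type, or more generally a Mori dream space. We show that for every $\mbQ$-factorial KLT pair $(X,\Delta)$, every $(K_X+\Delta)$-MMP over $U$ terminates, and that only finitely many models occur in all of these programs together, even when $\Delta$ varies in a polytope. The dimension, the degenerate fibers and the choice of extremal rays are arbitrary, and no bigness or pseudo-effectivity is assumed. We also prove termination when the generic fiber is rationally connected of Calabi--Yau type, given good minimal models up to the dimension of the fiber. The main tool is a relative form of Izumi's inequality.
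\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Finiteness of models is known in the presence of an ample divisor in the boundary: see \cite[Corollary 1.1.5]{BCHM10} in characteristic $0$, and \cite{Das20} for $3$-folds in characteristic $p>5$, where it is applied to the cone of nef curves. It gives termination of the minimal model program with scaling. For an arbitrary choice of extremal rays, and without the ample divisor, the following is one of the main open problems of the subject.

\begin{conjecture}\label{con:termination}
Let $(X,\Delta)$ be a $\mbQ$-factorial KLT pair, projective over $U$. Then every $(K_X+\Delta)$-MMP over $U$ terminates.
\end{conjecture}

There has been much recent progress over $\mbC$. Han, Qi and Zhuang \cite{HQZ25} bounded the Cartier indices along any MMP of general type. Hashizume \cite{Has26} proved the conjecture when the boundary is big; see also \cite{TF26}. Adding a small multiple of $\pm(K_X+\Delta)$ to the boundary, this covers the cases in which $K_X+\Delta$ or $-(K_X+\Delta)$ is big. A proof for $4$-folds with rational boundary is given in \cite{Ope26b}, and \cite{TU26} treats some uniruled pairs by special termination. Landi \cite{Lan26} proved the lower semicontinuity of minimal log discrepancies, which is one of the two hypotheses in Shokurov's approach \cite{Sho04}.

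In this article we prove the conjecture in every dimension under a condition on the generic fiber of $X\to U$ alone. The condition does not involve $\Delta$.

\begin{theorem}\emph{(Finiteness of models)}\label{thm:finite}
Let $\pi:X\to U$ be a contraction of normal complex projective varieties, with $X$ $\mbQ$-factorial. Suppose that the geometric generic fiber of $\pi$ is a Mori dream space, for instance of Fano type. Let $\mcC\subset\WDiv_\mbR(X)$ be a polytope of effective divisors such that $(X,\Delta)$ is KLT for every $\Delta\in\mcC$. Then:
\begin{enumerate}
\item There is an integer $l$ such that, for every $\Delta\in\mcC$, every $(K_X+\Delta)$-MMP over $U$ has at most $l$ steps.
\item Only finitely many birational contractions $X\rtmap Y$ occur in all of these programs together.
\item If $Y$ occurs in a $(K_X+\Delta)$-MMP over $U$, then $\NE(Y/U)$ has only finitely many $(K_Y+\Delta_Y)$-negative extremal rays.
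\end{enumerate}
In particular, these programs produce only finitely many log minimal models and Mori fiber spaces.
\end{theorem}

\begin{remark}
The hypothesis is much weaker than asking $X$ to be of Fano type, or a Mori dream space, over $U$. It is preserved by any modification of $X$ over a proper closed subset of $U$. For example, let $U$ be a curve and let $X$ be the blow-up of $\mbP^2\times U$ at ten very general points of one fiber. Then $\NE(X/U)$ is the cone of curves of $\mbP^2$ blown up at these points, which is not polyhedral. The two extreme cases of the theorem were known: if $U$ is a point it follows from \cite{HK00}, and if $\pi$ is birational then every boundary is big over $U$. In between, none of $\Delta$, $K_X+\Delta$ and $-(K_X+\Delta)$ need be big over $U$.
\end{remark}

Next we allow generic fibers with infinitely many birational contractions. We say that a variety $F$ is of \emph{Calabi--Yau type} if there is a $\mbQ$-divisor $B\geq0$ such that $(F,B)$ is KLT and $K_F+B\sim_\mbQ0$.

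\begin{theorem}\label{thm:cy}
Let $\pi:X\to U$ be a contraction of normal complex projective varieties whose geometric generic fiber $F$ is rationally connected and of Calabi--Yau type. Assume that projective LC pairs of dimension at most $\dim F$ with pseudo-effective log canonical divisor have good minimal models. Let $(X,\Delta)$ be any $\mbQ$-factorial KLT pair with $\Delta$ a $\mbQ$-divisor. Then every $(K_X+\Delta)$-MMP over $U$ terminates.
\end{theorem}

\begin{remark}
The assumption on good minimal models is classical for $\dim F\leq3$, and a proof in all dimensions is presented in \cite[Theorem 11.1]{Ope26a}. We use it only through Fulin Xu's theorem on the cone conjecture \cite{Xu26}. When $U$ is a point, Theorem \ref{thm:cy} follows quickly from \cite{Xu26}, \cite{Lan26} and \cite{Sho04}. The content of the theorem is again that the degenerate fibers are arbitrary. In particular, the pseudo-automorphisms of $F$ need not act on $X$ in codimension one.
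\end{remark}

Both theorems have consequences for the absolute MMP.

\begin{corollary}\label{cor:absolute}
In Theorems \ref{thm:finite} and \ref{thm:cy}, suppose that $U$ contains no rational curves; for instance, $\pi$ is the Stein factorization of a morphism to an abelian variety. Then the conclusions hold for every $(K_X+\Delta)$-MMP over $\operatorname{Spec}\mbC$.
\end{corollary}

{\bf Some remarks about the paper.}
We do not prove Conjecture \ref{con:termination} in general, and our arguments need characteristic $0$. Both theorems rely on the recent preprint \cite{Lan26}.

The idea of bounding Cartier indices along an MMP through local volumes is taken from \cite{HQZ25}. The idea of passing to a finite set of linear forms defined by extremal rays is taken from \cite{Has26}, and Lemma \ref{lem:shokurov} is Shokurov's argument. What is new is the way we bound local volumes when no divisor stays uniformly big. On the generic fiber, an ample divisor of a model has the form $\sum\lambda_jD_j$ with the $D_j$ fixed and base point free. The ratios of the $\lambda_j$ are not controlled, so its volume, after rescaling, can be arbitrarily small. We order the $\lambda_j$ and treat one scale at a time. This works because of an Izumi inequality whose error depends only on the degree along the fibers of a fibration. For absolute forms of Izumi's inequality, and for the intersection argument on a special fiber that we use, see \cite{BFJ14}.

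The inequality is proved in Section 3 and the main estimate in Section 4. In Section 5 we bound Cartier indices, and in Section 6 we prove the results above.

\section{Preliminaries}
We work over $\mbC$ and follow the terminology of \cite{KM98}. A \emph{contraction} is a projective morphism $\pi$ with $\pi_*\mcO_X=\mcO_U$. A \emph{birational contraction} is a birational map of normal projective varieties which extracts no divisor. A \emph{$(K_X+\Delta)$-MMP over $U$} is any sequence of divisorial contractions and flips of negative extremal rays over $U$. We call a KLT variety a Mori dream space if a small $\mbQ$-factorialization of it is one in the sense of \cite{HK00}. Varieties of Fano type are Mori dream spaces by \cite[Corollary 1.3.2]{BCHM10}.

\begin{definition}
Let $K$ be a function field over $\mbC$. A \emph{model} of $K$ is a normal projective variety with function field $K$. A \emph{divisor over $K$} is the valuation $w$ given by the order along a prime divisor on some model; we use the same letter for a prime divisor and its valuation. If $D$ is a $\mbQ$-Cartier divisor on a model, then $w(D)$ is the coefficient of $w$ in the pullback of $D$. The \emph{trace} of $D$ on another model $T$ is the Weil $\mbQ$-divisor
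\[D_T=\sum_{E\subset T}E(D)\,E.\]
For a Weil $\mbQ$-divisor $G$ on $T$ we put $w^+(G)=\inf w(G')$, where $G'$ runs over the $\mbQ$-Cartier divisors with $G'\geq G$ near the generic point of the center of $w$ on $T$.
\end{definition}

The function $w^+$ is monotone, subadditive and positively homogeneous, and $w^+(G)=w(G)$ if $G$ is $\mbQ$-Cartier. We write $A_{X,\Delta}(w)$ for the log discrepancy. The letter $C$ denotes a positive constant which may change from line to line.

\begin{lemma}\label{lem:basic}
Let $W$ be a smooth model of $K$ of dimension $n$, and put $A=A_W$. The following hold for all divisors $w$ over $K$, with $C$ independent of $w$.
\begin{enumerate}
\item If $H$ is very ample on $W$ and $G\in|mH|$, then $w(G)\leq m(H^n)A(w)$.
\item If $D$ is a fixed $\mbQ$-Cartier divisor on a model, then $|w(D)|\leq CA(w)$. In particular $|w(f)|\leq CA(w)$ for a fixed $f\in K^\times$.
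\item If $(V,\Theta)$ is a fixed sub-KLT pair on a model, then $C^{-1}A\leq A_{V,\Theta}\leq CA$.
\item If $\partial$ is a fixed $\mbC$-derivation of $K$, then $w(\partial f)\geq w(f)-CA(w)$ for all $f\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The multiplicities of $G$ are at most $m(H^n)$, so $(W,G/m(H^n))$ is LC.

(2) There is an effective divisor $G$ on $W$ with $-G\leq D\leq G$ after pullback to a common model. Apply (1).

(3) Pull back to a log resolution $V'$ which dominates $W$. If the coefficients of the crepant boundary are at most $\theta\in[0,1)$, then $A_{V,\Theta}\geq(1-\theta)A_{V'}$, while $A_{V,\Theta}\leq CA_{V'}$ by (2). The same applies to $(W,0)$.

(4) By Cramer's rule, a regular vector field on an open subset of $W$ has a pole of order at most $A(w)-1$ along $w$. So it lowers $w$ by at most $A(w)$. The poles of $\partial$ on $W$ are bounded by a fixed divisor, to which we apply (2).
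\end{proof}

For an irreducible closed subset $V\subsetneq X$, let $\mld(V)$ be the minimum of $A_{X,\Delta}(w)$ over the divisors $w$ with center $V$. A general closed point $x\in V$ satisfies $\mld(x)=\mld(V)+\dim V$; see \cite{Amb99}. We will use the following three results.

\begin{theorem}\emph{\cite[Theorem 1.1]{Lan26}}\label{thm:lsc}
Let $(X,\Delta)$ be a KLT pair with $\Delta$ an effective $\mbQ$-divisor. Then $x\mapsto\mld(x)$ is lower semicontinuous on the closed points of $X$. In particular $\mld(x)\leq\dim X$.
\end{theorem}

Let $v$ be a valuation centered at a closed point $y$ of an $n$-dimensional variety $Y$. Put $\mfa_t(v)=\{f\in\mcO_{Y,y}:v(f)\geq t\}$ and
\[\vol(v)=\lim_{t\to\infty} n!\,t^{-n}\dim_\mbC\mcO_{Y,y}/\mfa_t(v).\]

\begin{theorem}\emph{\cite[Corollary 1.4]{XZ21}, \cite[Theorem 2.4]{HQZ25}}\label{thm:index}
Let $y\in Y$ be a closed KLT point of dimension $n$. Suppose that $A_Y(v)^n\vol(v)\geq\delta>0$ for every divisor $v$ with center $y$. Then every $\mbQ$-Cartier Weil divisor has Cartier index at most $n^n/\delta$ at $y$.
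\end{theorem}

Here we have used that the normalized volume of $y\in Y$ is the infimum over divisorial valuations \cite{LX20}.

\begin{theorem}\emph{\cite[Theorem 1.3 and Corollary 1.6]{Xu26}}\label{thm:xu}
Assume that projective LC pairs of dimension at most $d$ with pseudo-effective log canonical divisor have good minimal models. Let $(F,B)$ be a rationally connected $\mbQ$-factorial projective KLT pair of dimension $d$ with $K_F+B\equiv0$. Then:
\begin{enumerate}
\item $\operatorname{Aut}(F,B)$ has a rational polyhedral fundamental domain on the effective nef cone.
\item The group $\PsAut(F,B)$ of pseudo-automorphisms has a rational polyhedral fundamental domain on the effective movable cone. It has finitely many orbits on the nef cones of the small $\mbQ$-factorial modifications of $F$.
\item Every nef $\mbQ$-divisor on $F$ is semi-ample.
\end{enumerate}
\end{theorem}

\section{A relative Izumi inequality}
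Let $L\subsetneq K$ be function fields over $\mbC$, with $L$ algebraically closed in $K$. Fix a transcendence basis $y=(y_1,\ldots,y_k)$ of $K$ over $L$, and let $d=[K:L(y)]$. Fix smooth models $Z$ of $L$ and $W$ of $K$, and put $A=A_W$.

\begin{definition}
For $s\in K^\times$, let $x^d+c_1x^{d-1}+\cdots+c_d$ be its characteristic polynomial over $L(y)$. For an integer $m\geq1$ put
\[S_m=\{s\in K^\times: c_t\in L[y]\text{ and }\deg c_t\leq tm\text{ for }1\leq t\leq d\}.\]
Let $u$ be a trivial or discrete real valuation of $L$ over $\mbC$. Its \emph{Gauss extension} to $L(y)$ is given by $u_G(\sum a_Iy^I)=\min_Iu(a_I)$. We put
\[g_u(s)=\min_{1\leq t\leq d}\frac{u_G(c_t)}{t}.\]
\end{definition}

By the Newton polygon, $g_u(s)$ is the minimum of $\xi(s)$ over the extensions $\xi$ of $u_G$ to $K$. Note that $S_m$ is stable under multiplication by $L^\times$: no condition is imposed in the direction of $Z$.

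\begin{proposition}\label{pro:izumi}
There are an effective divisor $\Sigma$ on $Z$ and a constant $C$ such that the following hold for all $m\geq1$ and $s\in S_m$.
\begin{enumerate}
\item For every $u$ and every extension $\xi$ of $u_G$ to $K$,
\[g_u(s)\leq\xi(s)\leq g_u(s)+m\,u(\Sigma).\]
\item For every divisor $w$ over $K$, with $u=w|_L$,
\[|w(s)-g_u(s)|\leq CmA(w).\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) If $u$ is trivial, all the terms vanish. So let $u$ be discrete. We must show that any two values $\xi(s)$ differ by at most $m\,u(\Sigma)$.

Suppose first that $k=1$. Then $K$ is the function field of a smooth geometrically connected projective curve over $L$. The function $y$ maps it to $\mbP^1$ with degree $d$, and $s$ is a section of $y^*\mcO(m)$. The stack of stable maps is proper. Hence, after an alteration $Z_1\to Z$, the curve extends to a flat projective family $\mcX\to Z_1$ of connected nodal curves with a morphism $y:\mcX\to\mbP^1$. Let $N$ bound the number of nodes in a fiber. The relative singular scheme is finite over $Z_1$ and does not dominate it. So it is a subscheme of the pullback of an effective divisor $\Sigma_1$ on $Z$.

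Embed the valuation ring of an extension of $u$ to $\mbC(Z_1)$ into a complete discrete valuation ring $R$ with algebraically closed residue field. Rescale $u$ so that a uniformizer $\tau$ of $R$ has value $1$. The surface $\mcX_R$ is normal. At a node $q$ of its special fiber it has an equation $z_1z_2=\tau^{\ell_q}$, and $\ell_q\leq u(\Sigma_1)$. Let $F_a$ be the components of the special fiber, and write the divisor of the rational section $s$ of $y^*\mcO(m)$ as
\[G+\sum_a b_aF_a,\]
where $G$ is effective and horizontal.

Since the generic curve is geometrically integral, each $\xi$ has an extension to the function field of $\mcX_R$ which lies over the Gauss valuation of $\mbP^1_R$. This extension is the order along a component $F_a$ dominating $\mbP^1$. Thus each $\xi(s)$ is one of the numbers $b_a$.

Fix a real number $b$ and let $F_{\leq b}$ be the sum of the $F_a$ with $b_a\leq b$. Two branches at $q$ have local intersection number $1/\ell_q$, and the whole fiber is numerically trivial. Therefore
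\[md\geq\Bigl(G+\sum_a b_aF_a\Bigr)\cdot F_{\leq b}\geq\sum_q\frac{b_{a'}-b_a}{\ell_q},\]
where $q$ runs over the nodes joining components $F_a$ and $F_{a'}$ with $b_a\leq b<b_{a'}$. All the terms on the right are positive. So $|b_a-b_{a'}|\leq md\,u(\Sigma_1)$ whenever $F_a$ meets $F_{a'}$. As the fiber is connected, $\Sigma=Nd\,\Sigma_1$ works.

Now let $k>1$. By Bertini's irreducibility theorem, a general line in $\mathbb{A}^k_L$ has geometrically irreducible preimage in the normalization of $\mathbb{A}^k_L$ in $K$. The directions defined over $\mbC$ are Zariski dense. Hence, after a change of the $y_i$ by an element of $\operatorname{GL}_k(\mbC)$, the field $L'=L(y_1,\ldots,y_{k-1})$ is algebraically closed in $K$. Such a change affects neither $S_m$ nor $u_G$.

Apply the case $k=1$ to $L'$, its model $Z\times\mbP^{k-1}$, and the Gauss extension $u'$ of $u$ to $L'$. It bounds the differences by $m\,u'(\Sigma')$, for a fixed effective divisor $\Sigma'$ on $Z\times\mbP^{k-1}$. The equation of $\Sigma'$ is a form whose coefficients are sections of a line bundle on $Z$. If $\Sigma$ is the divisor of one nonzero coefficient, then $u'(\Sigma')\leq u(\Sigma)$. This proves (1).

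(2) We first claim that every nonzero $P\in L[y]$ of degree at most $e$ satisfies
\begin{equation}\label{eqn:polynomial}
|w(P)-u_G(P)|\leq CeA(w).
\end{equation}
We have $|w(y_i)|\leq CA(w)$, which gives $w(P)\geq u_G(P)-CeA(w)$. Conversely, by Taylor's formula each coefficient of $P$ is a $\mbQ$-linear combination of terms $y^J\partial^IP$ with $|I|,|J|\leq e$, where $\partial_i=\partial/\partial y_i$. The $\partial_i$ extend to fixed derivations of $K$. So Lemma \ref{lem:basic}(4) gives $u_G(P)\geq w(P)-CeA(w)$, as claimed.

Write $g=g_u(s)$. By \eqref{eqn:polynomial}, $w(c_t)\geq t(g-CmA(w))$ for all $t$. Extend $w$ to an algebraic closure of $K$. Then every root of the characteristic polynomial of $s$ has value at least $g-CmA(w)$. In particular this holds for $s$.

The product of the roots is $\pm c_d$, and $u_G(c_d)$ is a sum of $d$ values $\xi(s)$. By (1) and \eqref{eqn:polynomial},
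\[w(c_d)\leq dg+dm\,u(\Sigma)+CmA(w)\leq dg+CmA(w).\]
Subtracting the lower bounds for the other $d-1$ roots, we get $w(s)\leq g+CmA(w)$.
\end{proof}

\section{Orders of a fixed divisor on varying models}
In this section we fix the following data:
\begin{itemize}
\item a smooth model $W$ of a function field $K$, with $A=A_W$, and a surjective morphism from $W$ to a projective variety $U$;
\item effective divisors $D_1,\ldots,D_r$ on $W$ with $|D_j|$ base point free;
\item an effective Cartier divisor $\Sigma_0$ on $U$ and a number $c_0>0$.
\end{itemize}

\begin{definition}\label{def:admissible}
A model $T$ of $K$ over $U$ is \emph{admissible} if:
\begin{enumerate}
\item Every prime divisor $E$ of $T$ satisfies $A(E)\leq c_0$. Moreover, either $E$ is a divisor on $W$ or $E(\Sigma_0)>0$.
\item There are an ample $\mbQ$-divisor $\omega$ on $T$ and rational numbers $\lambda_j\geq0$ such that $w(\omega)=\sum_j\lambda_jw(D_j)$ for every divisor $w$ over $K$ which is trivial on $\mbC(U)$.
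\end{enumerate}
\end{definition}

The following is our main estimate. The point is that the constant does not depend on the $\lambda_j$.

\begin{theorem}\label{thm:estimate}
For every divisor $H$ on $W$ there is a constant $C$ such that
\[w^+(H_T)\leq CA(w)\]
for every admissible model $T$ and every divisor $w$ over $K$.
\end{theorem}

\begin{proof}
There are finitely many ways to discard the indices with $\lambda_j=0$ and to order the others. So we may restrict attention to the models with
\[\lambda_1\geq\lambda_2\geq\cdots\geq\lambda_r>0.\]
By Lemma \ref{lem:basic}(3), we may replace $W$ by a fixed higher model, after enlarging $c_0$. Call a Cartier divisor $H$ on a model of $K$, or on a model of a subfield, \emph{controlled} if it satisfies the required inequality for some $C$. Principal divisors and Cartier divisors on $U$ have Cartier trace on $T$, so they are controlled by Lemma \ref{lem:basic}(2). Sums of controlled divisors are controlled, and so is any divisor bounded above by a controlled one.

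Let $h_j:W\to\mbP^{N_j}$ be the morphism defined by $|D_j|$. For $0\leq j\leq r$, let $L_j$ be the algebraic closure in $K$ of the function field of the image of
\[W\to U\times\mbP^{N_1}\times\cdots\times\mbP^{N_j}.\]
By Definition \ref{def:admissible}(2), $\sum D_j$ is big over $U$. Hence $L_r=K$. We prove by induction on $j$ that
\begin{equation}\label{eqn:induction}
\text{every Cartier divisor on a model of $L_j$ is controlled.}
\end{equation}
Let $H_U$ be ample on $U$. Then $H_U+D_1+\cdots+D_j$ is the pullback of a big divisor on a model of $L_j$. Up to a principal divisor, every divisor in \eqref{eqn:induction} is bounded above by a multiple of it. This settles the case $j=0$. For the inductive step it remains to show that $D_j$ is controlled. Put $L=L_{j-1}$. We may assume that $L\neq K$.

\smallskip
\emph{Step 1: choices independent of $T$.}
We may assume that there is a morphism $f:W\to Z$ to a smooth model of $L$, through which $W\to U$ and $h_1,\ldots,h_{j-1}$ factor. The divisor $D=D_j+\cdots+D_r$ is base point free, and it is big on the generic fiber $W_L$ of $f$. Let $k=\dim W_L$, and choose general functions $y_1,\ldots,y_k\in H^0(W,D)$. Then $(1:y_1:\cdots:y_k)$ defines a generically finite surjective morphism $\rho:W_L\to\mbP^k_L$, and $D$ is the pullback of the hyperplane at infinity. In the notation of Section 3, it follows that
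\[H^0(W_L,eD)\setminus\{0\}\subset S_e\qquad\text{for all }e\geq1.\]

Let $\Sigma$ be the divisor on $Z$ given by Proposition \ref{pro:izumi}. We enlarge it so that:
\begin{itemize}
\item it contains the pullback of $\Sigma_0$ and the images of the $f$-vertical components of $D$;
\item $(f,\rho):W\rtmap Z\times\mbP^k$ is a morphism over $Z\setminus\Sigma$, and contracts no $f$-vertical divisor there.
\end{itemize}
Let $E$ be an $f$-vertical prime divisor of $W$ with $E(\Sigma)=0$. Its image in $Z\times\mbP^k$ is $P\times\mbP^k$ for a prime divisor $P$ of $Z$. Therefore
\begin{equation}\label{eqn:gauss}
E\text{ extends the Gauss extension of }E|_L,\qquad\text{and}\qquad E(D_j)=0.
\end{equation}

\emph{Step 2: a divisor of small order along $w$.}
Fix $T$ and $w$, and put $u=w|_L$. Choose $m$ such that $m\omega$ is very ample and $m\lambda_j$ is an integer. Choose $s\in K^\times$ such that $\dv s+m\omega$ is effective and does not contain the center of $w$. Then
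\begin{equation}\label{eqn:generator}
w(s)+m\,w(\omega)=0,\qquad E(s)+mE(\omega)\geq0\ \text{ for all divisors $E$ over $K$}.
\end{equation}
If $E$ is trivial on $L$, then $E(D_i)=0$ for $i<j$, and so
\begin{equation}\label{eqn:horizontal}
\lambda_jE(D_j)\leq E(\omega)=\sum_{i\geq j}\lambda_iE(D_i)\leq\lambda_jE(D).
\end{equation}
Hence $s\in H^0(W_L,m\lambda_jD)$, and $s\in S_{m\lambda_j}$.

Choose $t$ and a coefficient $a\in L^\times$ of the polynomial $c_t$ of $s$ with $u(a)=t\,g_u(s)$. By the definition of $g$, we have $u'(a)\geq t\,g_{u'}(s)$ for every other $u'$. Consider the $\mbQ$-Cartier divisor
\[G=\omega+\frac{1}{tm}\dv a\]
on $T$. By \eqref{eqn:generator} and Proposition \ref{pro:izumi}(2),
\begin{equation}\label{eqn:small}
w(G)=\frac{g_u(s)-w(s)}{m}\leq C\lambda_jA(w).
\end{equation}

\emph{Step 3: comparison with $D_j$.}
We claim that there is a constant $C'$, independent of $T$ and $w$, such that
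\begin{equation}\label{eqn:comparison}
\lambda_j(D_j)_T\leq G+C'\lambda_j\Sigma_T.
\end{equation}
Let $E$ be a prime divisor of $T$ and put $u'=E|_L$. If $u'$ is trivial, then $E(G)=E(\omega)$ and we use \eqref{eqn:horizontal}. Otherwise \eqref{eqn:generator} gives
\[E(G)\geq E(\omega)+\frac{g_{u'}(s)}{m}\geq\frac{g_{u'}(s)-E(s)}{m}.\]
There are two cases.

If $E(\Sigma)=0$, then $E$ is a divisor on $W$ by Definition \ref{def:admissible}(1). By \eqref{eqn:gauss} and Proposition \ref{pro:izumi}(1), we have $E(s)=g_{u'}(s)$. Hence $E(G)\geq0=E(D_j)$.

If $E(\Sigma)\geq1$, we use $A(E)\leq c_0$. Proposition \ref{pro:izumi}(2) gives $E(G)\geq-Cc_0\lambda_j$, and Lemma \ref{lem:basic}(2) gives $E(D_j)\leq Cc_0$. So any integer $C'\geq2Cc_0$ works. This proves \eqref{eqn:comparison}.

Now apply $w^+$ to \eqref{eqn:comparison}, use \eqref{eqn:small}, and divide by $\lambda_j$. We get
\[w^+\bigl((D_j)_T\bigr)\leq CA(w)+C'w^+(\Sigma_T).\]
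The divisor $\Sigma$ is controlled by induction. Hence so is $D_j$.
\end{proof}

\section{Boundedness of Cartier indices}
In this section $\pi:X\to U$ is a contraction of normal projective varieties, and $X$ is $\mbQ$-factorial and KLT of dimension $n$. Let $\kappa=\mbC(U)$. Let $F=X_{\bar\kappa}$ be the geometric generic fiber.

\begin{definition}\label{def:polyhedral}
A set $\mcM$ of birational contractions $X\rtmap Y$ over $U$ is \emph{generically polyhedral} if there are base point free divisors $H_1,\ldots,H_r$ on a birational model of $F$, and a finitely generated group $\Gamma$ of birational self-maps of $F$, with the following properties.
\begin{enumerate}
\item Either $\Gamma$ is trivial, or $\Gamma\subset\PsAut(F,B)$ for a KLT pair $(F,B)$ with $K_F+B\sim_\mbQ0$.
\item For each $Y\in\mcM$ there are an ample divisor $\omega$ on $Y$, an element $g\in\Gamma$ and rational numbers $\lambda_j\geq0$ such that
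\[g^*(\omega|_{Y_{\bar\kappa}})\sim_\mbQ\sum\lambda_jH_j\]
after pullback to a common resolution.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:examples}
In the situation of Theorem \ref{thm:finite} or of Theorem \ref{thm:cy}, the set of all birational contractions of $X$ over $U$ is generically polyhedral. In the first case $\Gamma$ can be taken to be trivial.
\end{lemma}

\begin{proof}
The map $F\rtmap Y_{\bar\kappa}$ is a birational contraction. We may replace $F$ by a small $\mbQ$-factorialization.

Suppose that $F$ is a Mori dream space. By \cite[Proposition 1.11]{HK00}, every birational contraction of $F$ is one of finitely many small modifications followed by a morphism. The nef cone of each small modification is generated by finitely many semi-ample divisors, and numerical and $\mbQ$-linear equivalence agree. We take for the $H_j$ suitable multiples of these generators.

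Now let $F$ be rationally connected, with $(F,B)$ KLT and $K_F+B\sim_\mbQ0$. The field $\bar\kappa$ is isomorphic to $\mbC$, so Theorem \ref{thm:xu} applies to $(F,B)$ and to its small $\mbQ$-factorial modifications. We obtain finitely many such modifications $F_i$, and cones $\Pi_i$ generated by finitely many base point free divisors on $F_i$. The $\PsAut(F,B)$-translates of the $\Pi_i$ cover the effective nef cones of all small $\mbQ$-factorial modifications. Let the $H_j$ be the generators of all the $\Pi_i$.

A group of lattice automorphisms of a non-degenerate cone with a rational polyhedral fundamental domain is finitely generated \cite[Section 4]{Loo14}. Hence there is a finitely generated subgroup $\Gamma\subset\PsAut(F,B)$ with the same image in $\operatorname{GL}(N^1(F))$.

Let $M$ be the trace of $\omega|_{Y_{\bar\kappa}}$ on $F$. It is big and movable, so by \cite{BCHM10} it is nef on some small $\mbQ$-factorial modification. Hence $g^*M\equiv\sum\lambda_jH_j$ on some $F_i$, where $g\in\Gamma$ and only generators of $\Pi_i$ occur. This is a $\mbQ$-linear equivalence, as $F$ is rationally connected. Since $F\rtmap Y_{\bar\kappa}$ is a birational contraction, $M$ and $\omega|_{Y_{\bar\kappa}}$ have the same section ring. On a common resolution, divisible multiples of $g^*(\omega|_{Y_{\bar\kappa}})$ and of $\sum\lambda_jH_j$ are therefore the free parts of the same linear system. This gives (2).
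\end{proof}

\begin{theorem}\label{thm:bounded-index}
Let $\mcM$ be a generically polyhedral set of $\mbQ$-factorial birational contractions of $X$ over $U$. Suppose that there is $c>0$ with $A_Y\geq cA_X$ for all $Y\in\mcM$.
\begin{enumerate}
\item There is an integer $N>0$ such that $NG$ is Cartier for every $Y\in\mcM$ and every integral Weil divisor $G$ on $Y$.
\item Suppose that $\Gamma$ is trivial, and let $D$ be a Cartier divisor on $X$. Then there is a constant $C$ such that $|v(D_Y)|\leq CA_X(v)$ for all $Y\in\mcM$ and all divisors $v$ over $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a finite extension $\kappa'$ of $\kappa$ over which the $H_j$, the divisor $B$ and generators of $\Gamma$ are defined. Put $K=\mbC(X)\otimes_\kappa\kappa'$. This is a field, on which $\Gamma$ acts by $\kappa'$-automorphisms. Let $X'$ and $Y'$ be the normalizations of $X$ and $Y$ in $K$. Every prime divisor of $Y'$ is a prime divisor of $X'$.

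\smallskip
\textbf{Claim.} There are a smooth model $W$ of $K$ over $U$, an effective Cartier divisor $\Sigma_0$ on $U$ and $c_0>0$ such that, for all $g\in\Gamma$:
\begin{itemize}
\item $A_W(gw)\leq c_0A_W(w)$ for every divisor $w$ over $K$;
\item if $E$ is a prime divisor of $X'$, then $A_W(gE)\leq c_0$, and either $gE$ is a divisor on $W$ or $(gE)(\Sigma_0)>0$.
\end{itemize}

\begin{proof}[Proof of the Claim]
If $\Gamma$ is trivial, take a resolution of $X'$. Otherwise let $\sigma_0$ be a rational $m$-canonical form on $X_{\kappa'}$ with divisor $-mB$. Then $g^*\sigma_0=\chi(g)\sigma_0$ with $\chi(g)\in\kappa'$. As $(F,B)$ is KLT, the integral of $|\sigma_0|^{2/m}$ over a general fiber is finite and positive, and it is preserved by $g$. So the rational function $\chi(g)$ has absolute value $1$ on a dense open set, and it is constant.

Multiply $\sigma_0$ by a nonzero rational $m$-canonical form of $\kappa'$ over $\mbC$. We get a rational $m$-canonical form $\sigma$ of $K$ which is $\Gamma$-invariant up to constants. For any effective Cartier divisor $\Sigma_1$ on $U$, the function
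\[A^*(w)=1+\tfrac1m\operatorname{ord}_w(\sigma)+w(\Sigma_1)\]
is then $\Gamma$-invariant. Let $W\to X'$ be a resolution on which $\dv\sigma$ has simple normal crossing support. Then $A^*$ is the log discrepancy function of the sub-pair $(W,-\frac1m\dv\sigma-\Sigma_1)$. Its horizontal coefficients are less than $1$, and we choose $\Sigma_1$ so that its vertical coefficients are at most $0$. The sub-pair is then sub-KLT.

Only finitely many divisors exceptional over $W$ have $A^*\leq1$, by \cite[Proposition 2.36]{KM98}. We replace $W$ by a smooth model containing them all. The prime divisors of $X'$ satisfy $A^*\leq1$, except for finitely many vertical ones. Choose $\Sigma_0$ containing the images of the latter. Since $A^*$ and $w\mapsto w(\Sigma_0)$ are $\Gamma$-invariant, the Claim follows from Lemma \ref{lem:basic}(3).
\end{proof}

After blowing up $W$, we may assume that the $H_j$ are the restrictions to the generic fiber of effective divisors $D_j$ on $W$ with $|D_j|$ base point free. Given $Y\in\mcM$, take $g$ as in Definition \ref{def:polyhedral}. Let $T$ be the variety $Y'$, regarded as a model of $K$ through the identification twisted by $g$. The $\mbQ$-linear equivalence in Definition \ref{def:polyhedral} descends to $\kappa'$, and $\omega$ pulls back to an ample divisor on $T$. After changing this divisor by $\mbQ$-linear equivalence, the Claim shows that $T$ is admissible.

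Let $v$ be a divisor over $X$. Choose a divisor over $Y'$ whose restriction to $\mbC(X)$ is $ev$ for an integer $e\geq1$, and let $w$ be the corresponding divisor over $T$. The pullback of $K_X$ defines a sub-KLT pair on $W$. So the ramification formula, Lemma \ref{lem:basic}(3) and the Claim give
\begin{equation}\label{eqn:cover}
A_W(w)\leq CeA_X(v).
\end{equation}

For (2) we may assume that $D$ is effective. Here $T=Y'$, and $D_T$ is the pullback of the $\mbQ$-Cartier divisor $D_Y$. By Theorem \ref{thm:estimate} and \eqref{eqn:cover},
\[0\leq e\,v(D_Y)=w^+(D_T)\leq CeA_X(v).\]

For (1), suppose that the center of $v$ is a closed point $y\in Y$. Let $z\in T$ be the center of $w$. Fix a very ample divisor $H$ on $W$. By Theorem \ref{thm:estimate} there is a $\mbQ$-Cartier divisor $G'\geq H_T$ near $z$ with $w(G')\leq CA_W(w)$. For divisible $m$, let $\varphi_m$ be a local equation of $mG'$. If $0\neq f\in H^0(W,mH)$, then $f\varphi_m\in\mcO_{T,z}$. By Lemma \ref{lem:basic} and \eqref{eqn:cover},
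\[w(f\varphi_m)<e\,t_m,\qquad\text{where }t_m=C_1mA_X(v)\]
and $C_1$ does not depend on $Y$, $v$, $m$ or $f$.

Let $R=\mcO_{Y,y}$, and let $R'$ be its integral closure in the function field of $Y'$. The space $H^0(W,mH)$ injects into $\mcO_{T,z}/\mfa_{et_m}(w)$, which is a quotient of $R'/\mfa_{t_m}(v)R'$. The finite $R$-module $R'$ contains a free submodule of rank $d'=[\kappa':\kappa]$ with torsion quotient. Also $\mfa_t(v)$ contains the $\lceil t\rceil$-th power of the maximal ideal. Thus, for fixed $Y$ and $v$,
\[h^0(W,mH)\leq d'\dim_\mbC R/\mfa_{t_m}(v)+O(m^{n-1}).\]
Letting $m\to\infty$ we obtain
\[A_Y(v)^n\vol(v)\geq c^nA_X(v)^n\vol(v)\geq\frac{c^n(H^n)}{d'C_1^n}.\]
Now (1) follows from Theorem \ref{thm:index}.
\end{proof}

\section{Termination of flips and finiteness of models}
We include Shokurov's argument \cite{Sho04} in the form that we need.

\begin{lemma}\label{lem:shokurov}
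There is no infinite sequence of flips $(X_i,\Delta_i)\rtmap(X_{i+1},\Delta_{i+1})$ of projective KLT pairs such that $N(K_{X_i}+\Delta_i)$ is Cartier for a fixed $N$ and all $i$.
\end{lemma}

\begin{proof}
Suppose that there is one. All minimal log discrepancies lie in the finite set $\frac1N\mbZ\cap(0,n]$, where $n=\dim X_i$. Let $a$ be the smallest number such that infinitely many flipping loci contain a subvariety $V$ with $\mld(V)=a$. Let $d$ be a value of $\dim V$ which occurs for infinitely many of these flips.

After discarding finitely many flips, every subvariety of a flipping locus has $\mld\geq a$. A divisor centered in a flipped locus is centered in the corresponding flipping locus, and its log discrepancy strictly increases \cite[Lemma 3.38]{KM98}. So every subvariety of a flipped locus has $\mld>a$.

By Theorem \ref{thm:lsc}, the set $P_i=\{x\in X_i:\mld(x)\leq a+d\}$ is closed. A subvariety $V$ of dimension $d$ lies in $P_i$ if and only if $\mld(V)\leq a$. Hence $P_{i+1}$ meets the flipped locus in dimension less than $d$.

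Let $P_i^\circ$ be the complement of the flipping locus in $P_i$. It is isomorphic to the complement of the flipped locus in $P_{i+1}$. Write $b(\cdot)$ for the dimension of the span of the algebraic classes in Borel--Moore homology $H^{BM}_{2d}(\cdot,\mbQ)$. Restriction to an open subset is surjective on algebraic classes, and it is injective when the complement has dimension less than $d$. Therefore
\[b(P_{i+1})=b(P_i^\circ)\leq b(P_i).\]
The inequality is strict if the flipping locus contains a $d$-dimensional subvariety of $P_i$, because its class is nonzero by projectivity. This happens infinitely often, a contradiction.
\end{proof}

\begin{proposition}\label{pro:termination}
Let $\pi:X\to U$ be as in Section 5, and let $(X,\Delta)$ be KLT with $\Delta$ a $\mbQ$-divisor. A $(K_X+\Delta)$-MMP over $U$ whose models form a generically polyhedral set is finite.
\end{proposition}

\begin{proof}
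By Lemma \ref{lem:basic}(3) there is $c>0$ with $A_{X,\Delta}\geq cA_X$. Every model $Y$ in the program is $\mbQ$-factorial and satisfies
\begin{equation}\label{eqn:monotone}
A_Y\geq A_{Y,\Delta_Y}\geq A_{X,\Delta}\geq cA_X.
\end{equation}
By Theorem \ref{thm:bounded-index}(1), a fixed multiple of $K_Y+\Delta_Y$ is Cartier. There are only finitely many divisorial contractions in the program, so Lemma \ref{lem:shokurov} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cy}]
Combine Lemma \ref{lem:examples} and Proposition \ref{pro:termination}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $\mcM$ be the set of all models occurring in a $(K_X+\Delta)$-MMP over $U$ for some $\Delta\in\mcC$. A constant $c$ which works in \eqref{eqn:monotone} for the vertices of $\mcC$ works for all of $\mcC$. By Lemma \ref{lem:examples}, both parts of Theorem \ref{thm:bounded-index} apply to $\mcM$.

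Let $Y\rtmap Y^+$ be a step of one of these programs, with extremal ray $R$. By Theorem \ref{thm:lsc} there is a divisor $v$, centered at a closed point of the exceptional locus of $R$, with $A_Y(v)\leq n$. Then $A_X(v)\leq n/c$. For an $\mbR$-divisor $D$ on $X$ put
\[\ell(D)=v(D_{Y^+})-v(D_Y).\]
If $D_Y\cdot R=0$, then $D_Y$ and $D_{Y^+}$ are pulled back from the base of the contraction of $R$, so $\ell(D)=0$. Moreover $\ell(K_X+\Delta)<0$, since the log discrepancy of $v$ strictly increases. Hence $\ell$ is a positive multiple of the linear form $D\mapsto D_Y\cdot R$ on $N^1(X)$.

Fix Cartier divisors whose classes form a basis of $N^1(X)$. By Theorem \ref{thm:bounded-index}, the values of $\ell$ on them lie in $\frac1N\mbZ$ and are bounded independently of the step. So the forms $\ell$ of all the steps belong to a finite set $\Lambda$.

Fix $\Delta\in\mcC$. Choose a $\mbQ$-divisor $\Delta'$ with the same support, so close to $\Delta$ that $(X,\Delta')$ is KLT and every form in $\Lambda$ which is negative on $K_X+\Delta$ is negative on $K_X+\Delta'$. Every $(K_X+\Delta)$-MMP over $U$ is then a $(K_X+\Delta')$-MMP over $U$. It terminates by Proposition \ref{pro:termination}.

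On a given model $Y$, the form $\ell$ determines the ray $R$. So the tree of all $(K_X+\Delta)$-MMPs over $U$ is finitely branching. It has no infinite branch, so it is finite by K\H{o}nig's lemma. This tree depends only on the subset $\{\ell\in\Lambda:\ell(K_X+\Delta)<0\}$ of $\Lambda$. Hence there are finitely many trees as $\Delta$ varies in $\mcC$. This proves (1) and (2), and also (3) for rays of birational type.

Finally, a contraction $Y\to Z$ of fiber type over $U$ induces a rational contraction of the geometric generic fiber, and a Mori dream space has only finitely many of these \cite{HK00}. This rational contraction determines the general fibers of $Y\to Z$, and hence the ray. So each $Y$ has finitely many extremal contractions of fiber type over $U$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:absolute}]
Suppose that a model $Y$ in the program has a morphism to $U$. By the cone theorem, every $(K_Y+\Delta_Y)$-negative extremal ray is spanned by a rational curve, which is mapped to a point of $U$. So the contraction of the ray, and its flip, are over $U$. By induction the whole program is an MMP over $U$.
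\end{proof}

\end{document}
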